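\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\N}{\mathrm{N}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\begin{document}

\title{{\bf A proof of the infinitude of irregular primes for the Hurwitz numbers}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A prime $p\equiv 1$ (mod $4$) is irregular for $\Q(i)$, in the sense of Coates and Wiles, if it divides the numerator of a Hurwitz number $H_k$ with $k<p-1$. It is shown that there are infinitely many such primes, and that $\gg x^{3/4}/\log x$ of them lie below $x$. The primes come from an explicit polynomial, for which an analogue of the Friedlander--Iwaniec theorem is proved over the Gaussian integers.
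\end{abstract}

\section{Introduction.}

In 1899 Hurwitz \cite{hu} introduced the numbers which play the part of the Bernoulli numbers for the field $K=\Q(i)$. They are defined for positive $k\equiv 0$ (mod $4$) by
$$\sum_{(a,b)\neq(0,0)}\frac{1}{(a+bi)^k}=\frac{(2\varpi)^k}{k!}H_k,\qquad \varpi=2\int_0^1\frac{dt}{\sqrt{1-t^4}},$$
and they are rational: $H_4=1/10$, $H_8=3/10$, $H_{12}=567/130$. Their connection with the ray class fields $\textsf{K}_\fm$ of $K$ was found by Robert \cite{ro} and by Coates and Wiles, who proved the following analogue of Kummer's criterion. \medskip

\noindent {\bf Criterion} (\cite[Theorem 1]{cw1}, for $K=\Q(i)$). {\it Let $p\equiv1$ (mod $4$) be a prime and $\fp$ a prime of $K$ above $p$. The following are equivalent.

(a) The field $\textsf{K}_\fp$ has a cyclic extension of degree $p$ which is unramified outside $\fp$ and different from $\textsf{K}_{\fp^2}$.

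(b) The prime $p$ divides the numerator of some $H_k$ with $0<k<p-1$.} \medskip

Such a prime is called {\it irregular for} $\Q(i)$. The smallest is $61$, which divides the numerator of $H_{36}$. \medskip

For the Bernoulli numbers, Jensen \cite{je} proved in 1915 that there are infinitely many irregular primes. Carlitz \cite{ca} simplified the proof, and Ernvall \cite{er} extended the result to generalized Bernoulli numbers. Luca, Pizarro-Madariaga and Pomerance \cite{lpp} showed that at least $(1+o(1))\log\log x/\log\log\log x$ irregular primes lie below $x$. As far as I know, it has remained open whether infinitely many primes are irregular for $\Q(i)$. The classical arguments use the growth of the numerators, and this growth could be due entirely to primes $\equiv3$ (mod $4$), which divide the $H_k$ to high powers. The refinements of Montgomery \cite{mo} and Mets\"ankyl\"a \cite{me} give primes outside a prescribed subgroup of residue classes, so they do not reach the class $1$ (mod $4$). \medskip

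Here I will obtain irregular primes from rational points. Consider a Gaussian prime of the form
\begin{equation}\label{eq:pi}
\pi=u^2-3uw^2+9w^4,\qquad u,w\in\mathbb{Z}[i],\qquad \pi\equiv5+6i\pmod 8.
\end{equation}
The curve $y^2=x^3-\pi^3x$ has good reduction outside $\pi$, and it has a visible point over a cyclic cubic extension of $K$ of conductor $\pi$. Dividing this point by $\pi$, as in \cite{cw2}, gives condition (a). The closest earlier work is that of \^Onishi and Sairaiji \cite{os}, who use Asai's elliptic Gauss sums \cite{as} to relate the vanishing of $L$-values of prime quartic twists to congruences for the coefficients of the lemniscatic cosine. Points over cyclic cubic fields are used to produce vanishing twists in \cite{fkk}. In \cite{dhm}, rational primes $a^2+b^4$ are applied to a different notion of irregularity, with $p$ fixed and the curve varying. \medskip

Most of the work lies in showing that there are infinitely many primes \eqref{eq:pi}. This is an analogue over $\mathbb{Z}[i]$ of the theorem of Friedlander and Iwaniec \cite{fi} on primes $a^2+b^4$, and Sections 3--7 follow their plan. In particular, the symbol $[n]$ of Section 4 and the switching and enlarging of moduli in Section 5 are adapted from \cite{fi}. The spacing argument in Section 3 goes back to Fouvry and Iwaniec \cite{foi}. The treatment of $[n]$ over primes is modelled on \cite{fi,fimr}, and the averaging over the multiplier in Section 6.2 is in the spirit of Heath-Brown and Li \cite{hl}. The estimates needed over $\mathbb{Z}[i]$ are all proved below. Since a lower bound is enough, the linear sieve can take the place of the asymptotic sieve. \bigskip

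\noindent {\bf Main Theorem.} {\it There is a constant $c>0$ such that, for all large $x$, at least $c\,x^{3/4}/\log x$ primes $p\le x$ with $p\equiv13$ (mod $48$) divide the numerator of a Hurwitz number $H_k$ with $0<k<p-1$.} \bigskip

\noindent {\bf Corollary.} {\it Infinitely many primes are irregular for $\Q(i)$.} \bigskip

The proof is unconditional. It is particular to $\Q(i)$, and I make no claim about other imaginary quadratic fields.

\section{The curve $y^2=x^3-\pi^3x$.}

Put $R=\mathbb{Z}[i]$ and $\lambda=1+i$. Let $\pi$ satisfy \eqref{eq:pi}, assume that $p=|\pi|^2$ is a prime greater than $13$, and put $\fp=(\pi)$. Note that $\pi\nmid w$, since otherwise $\pi\mid u$ and $\pi^2\mid\pi$. \medskip

The polynomial $X^3-\pi X+\pi w^2$ is Eisenstein at $\fp$, and its discriminant is
$$\pi^2(4\pi-27w^4)=\pi^2(2u-3w^2)^2.$$
Hence a root $\alpha$ generates a cyclic cubic extension $F/K$, totally ramified at $\fp$. If a prime $\fq$ ramifies in $F$, it ramifies totally, so the polynomial is congruent to a cube $(X-c)^3$ modulo $\fq$. Then $3c\equiv0$ and $\pi\equiv-3c^2\equiv0$, so $\fq=\fp$. The ramification is tame, and therefore
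\begin{equation}\label{eq:F}
F\subseteq\textsf{K}_\fp.
\end{equation}

Now let $E$ be the curve $y^2=x^3-\pi^3x$, which has complex multiplication by $R$ over $K$. By \eqref{eq:pi} we may write $\pi^3=1+2i+8c$ with $c\in R$. The substitution $x=2iX-1$, $y=\lambda^3Y-2X-\lambda$ gives the model
$$Y^2+(1+i)XY+iY=X^3+iX^2+2cX+ic,$$
whose discriminant is $64\pi^9/\lambda^{12}=-\pi^9$. Thus $E$ has good reduction outside $\fp$. The endomorphism $\pi$ multiplies the invariant differential by $\pi$, so it is \'etale over $R[1/\pi]$. It follows that $K(E[\pi])/K$ is unramified outside $\fp$. This extension is abelian of degree dividing $p-1$, whence
\begin{equation}\label{eq:tors}
E[\pi]\subseteq E(\textsf{K}_\fp).
\end{equation}

\begin{lem}\label{lem:point}
The point $(-\pi\alpha,\pi^2w)$ lies in $E(F)$ and has infinite order.
\end{lem}

\begin{proof}
The first assertion is the identity $-\pi^3(\alpha^3-\pi\alpha)=\pi^4w^2$. At the prime of $F$ above $\fp$, the element $\alpha$ is a uniformizer and $\pi$ has valuation $3$. In the coordinates $x/\alpha^4$, $y/\alpha^6$ the curve is $y^2=x^3-(\pi^3/\alpha^8)x$, which reduces to $y^2=x^3$, and both coordinates of our point are units. So the point reduces to a nonzero element of the additive group in characteristic $p$. If it had finite order, $E(F)$ would therefore contain a point of order $p$. But $E$ has good reduction at a prime of $F$ above $\lambda$, where the residue field has at most $8$ elements. The reduced curve has at most $14$ points, and the torsion of odd order injects into it. This contradicts $p>13$.
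\end{proof}

By \eqref{eq:F}, \eqref{eq:tors} and Lemma \ref{lem:point}, the finitely generated $R$-module $M=E(\textsf{K}_\fp)$ has positive rank and nonzero $\pi$-torsion. Hence $M/\pi M$ has dimension at least $2$ over $\mathbb{F}_p$. The Kummer map embeds it in
$$\mathrm{Hom}\big(\mathrm{Gal}(\overline{K}/\textsf{K}_\fp),E[\pi]\big),$$
and its image is unramified outside $\fp$ because $\pi$ is \'etale there. Two independent homomorphisms cut out different cyclic extensions of degree $p$, and at most one of these is $\textsf{K}_{\fp^2}$. The Criterion now gives the following.

\begin{thm}\label{thm:irr}
If $\pi$ satisfies \eqref{eq:pi} and $p=|\pi|^2$ is a prime greater than $13$, then $p$ is irregular for $\Q(i)$.
\end{thm}

\noindent {\bf Example.} The choice $u=3+2i$, $w=1$ gives $\pi=5+6i$ and $p=61$. So the theorem accounts for the first irregular prime.

\section{The level of distribution.}

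\subsection{Notation and quoted results.}

Let $\omega$ be a primitive cube root of unity and $L=K(\omega)=\Q(\zeta_{12})$. The ring of integers of $L$ is the principal ideal domain $\OO=R+R\omega$. Write $\N$ for the absolute norm of $L$ and $z'$ for the conjugate of $z$ over $K$. We identify $z=r+s\omega$ with $(r,s)$, and hence $L\otimes\mathbb{R}$ with $\C^2$. Put
$$z^{(1)}=r+s\omega,\qquad z^{(2)}=r+s\bar\omega,\qquad \mathcal U=\{z\in\C^2: z^{(1)}z^{(2)}\ne0\}.$$
By the unit theorem, every nonzero ideal of $\OO$ has a {\it balanced} generator $z$, meaning that $|z^{(1)}|\asymp|z^{(2)}|$. An element or ideal of $\OO$ is {\it primitive} if no prime of $R$ divides it. {\it Odd} means prime to $\lambda$. Sums over moduli and divisors in $R$ are taken up to units, and $\tau$ counts divisors. We put $\e(c)=\exp(2\pi i\,\mathrm{Re}\,c)$. The lattice $R$ is self-dual for the pairing $\e(ab)$, which we use for all Fourier transforms. \medskip

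Throughout, $x$ is large, $y=x^{1/4}$ and $\ell=\log x$. Implied constants may depend on the fixed parameters $\varepsilon,\delta,\eta,B$ and on fixed smooth functions. Let $\rho$ be the residue of $\zeta_L$ at $1$. Mertens' theorem for $L$ gives
\begin{equation}\label{eq:mertens}
V(P):=\prod_{\fP\nmid6,\ \N\fP<P}\Big(1-\frac1{\N\fP}\Big)\sim\frac{Ce^{-\gamma_0}}{\log P},\qquad C=\frac1\rho\prod_{\fP\mid6}\Big(1-\frac1{\N\fP}\Big)^{-1},
\end{equation}
where $\gamma_0$ is Euler's constant. Three further standard results will be used. \medskip

\noindent {\it The large sieve} (see \cite{hx}). Let $H\ge1$, and suppose that every ball of radius $1/H$ in $(\C/R)^j$ contains at most $J$ of the points $\xi_1,\xi_2,\dots$. Then
\begin{equation}\label{eq:LS}
\sum_k\Big|\sum_{n\in R^j,\ |n|\ll H}\gamma_n\e(n\cdot\xi_k)\Big|^2\ll JH^{2j}\sum_n|\gamma_n|^2.
\end{equation}

\noindent {\it The sieve} (see \cite[Chapters 6, 11, 12]{oc}, and \cite{co} for ideals). Let $\mathcal P$ be a set of prime ideals of $\OO$ of norm less than $P$, and let $s\ge2$. There are weights $\theta^\pm(\fd)\in[-1,1]$, supported on squarefree products of primes of $\mathcal P$ with $\N\fd\le P^s$, such that the indicator function of the $n$ having no prime factor in $\mathcal P$ lies between $\sum_{\fd\mid n}\theta^-(\fd)$ and $\sum_{\fd\mid n}\theta^+(\fd)$, and
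\begin{equation}\label{eq:FL}
\sum_\fd\frac{\theta^\pm(\fd)}{\N\fd}=\big(1+O(e^{-s})\big)\prod_{\fP\in\mathcal P}\Big(1-\frac1{\N\fP}\Big).
\end{equation}
If $\mathcal P$ is the set of primes in \eqref{eq:mertens} and $s\le4$, the lower weights can be chosen so that, as $P\to\infty$,
\begin{equation}\label{eq:linear}
\sum_\fd\frac{\theta^-(\fd)}{\N\fd}\ge\Big(\frac{2e^{\gamma_0}\log(s-1)}{s}-o(1)\Big)V(P).
\end{equation}

\noindent {\it Mitsui's prime number theorem} \cite{mi}, in the form obtained by partial summation. Put $\Lambda_0(n)=\log\N n$ if $n$ is a prime element of $\OO$, and $\Lambda_0(n)=0$ otherwise. For a fixed smooth function $F$ with compact support in $\mathcal U$, and for $\xi\in\C^2$, put $F_\xi(z)=F(z)\e(\xi\cdot z)$. Let
\begin{equation}\label{eq:Z}
x^{1/5}\le Z\le x,\qquad T=Z^{1/4}.
\end{equation}
Then for every $B$, uniformly for $0\ne q\in R$ with $|q|\le\ell^B$, for $|\xi|\le\ell^B$, and for $\nu\in\OO$ prime to $q$,
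\begin{equation}\label{eq:mitsui}
\sum_{n\equiv\nu\ (q)}\Lambda_0(n)F_\xi(n/T)=\frac{Z}{\rho\,\#(\OO/q)^\times}\int_{\C^2}F_\xi+O(Z\ell^{-B}).
\end{equation}

\subsection{The sequence $A(z)$.}

Fix a smooth function $\phi\ge0$ on $\C$, not identically zero and supported in $|c-1|\le1/100$. For $z=u+v\omega$ put $\Psi(z)=\phi(u)\phi(v)$. For $z\in\OO$ put
$$A^*(z)=\Psi(z/y)\,\#\{w\in R: v=3w^2\}.$$
Let $A(z)=A^*(z)$ if $z\equiv z_0=3+2i+3\omega$ (mod $24$), and $A(z)=0$ otherwise. If $A(z)\neq0$, then $z$ is prime to $6$, we have $|z^{(1)}|\asymp|z^{(2)}|\asymp y$ and $x/2\le\N z\le2x$, and $\pi=zz'$ has the form \eqref{eq:pi}. Put
$$X=\frac{y^2\hat\phi(0)}{24^2}\sum_{w^2\equiv1\ (8)}\phi(3w^2/y)\asymp x^{3/4},\qquad A_\fd=\sum_{z\in\fd}A(z).$$
If $c\in R$ is squarefree and prime to $6$, then $c\mid u+3w^2\omega$ means that $c\mid u$ and $c\mid w$. As $u$ and $w$ are nonzero,
\begin{equation}\label{eq:Ac}
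A_{(c)}\ll X|c|^{-4}.
\end{equation}

Let $\ff$ be a primitive ideal with balanced generator $d$, and put $f=dd'\in R$. Then $\ff$ has an $R$-basis $f,\ b+\omega$, and $u+v\omega\in\ff$ if and only if $u\equiv bv$ (mod $f$).

\begin{lem}\label{lem:space}
As $\ff$ runs over the primitive ideals with $\N\ff\asymp E$, every disc of radius $E^{-1/2}$ in $\C/R$ contains $O(1)$ of the points $b/f$, counted with multiplicity.
\end{lem}

\begin{proof}
Write $f/d=d'=r+s\omega$ and $(b+\omega)/d=r_1+s_1\omega$. Taking determinants gives $rs_1-r_1s=1$. Suppose that $|s|\ge|r|$, so that $|s|\asymp E^{1/4}$. Then
$$\frac{b+\omega}{f}=\frac{s_1}{s}-\frac{1}{sd'},\qquad\text{and so}\qquad \frac bf=\frac{s_1}s+O(E^{-1/2}).$$
Distinct fractions $s_1/s$ are $\gg E^{-1/2}$ apart. The class of $s_1/s$ modulo $R$ leaves four choices for $s$ and then determines $r$ modulo $s$, so it arises from $O(1)$ ideals. When $|r|>|s|$, use $r_1/r$ instead.
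\end{proof}

Call an ideal $\fd$ {\it admissible} if it is prime to $6$ and $\fd=c\ff$, where $c\in R$ is squarefree and $\ff$ is primitive and prime to $c$. Every squarefree ideal prime to $6$ is admissible.

\begin{prop}\label{prop:I}
For $0<\delta<1/10$ we have
$$\sum_{\fd\ \mathrm{admissible},\ \N\fd\le x^{3/4-\delta}}\Big|A_\fd-\frac X{\N\fd}\Big|\ll Xx^{-\delta/20}.$$
\end{prop}

\begin{proof}
Put $\eta=\delta/10$. By \eqref{eq:Ac} and the divisor bound, the terms with $|c|>x^\eta$ contribute $O(Xx^{\varepsilon-2\eta})$. Now fix $c$ with $|c|\le x^\eta$.

The element $u+3w^2\omega$ lies in $c\ff$ and is congruent to $z_0$ modulo $24$ if and only if
$$c\mid w,\qquad w^2\equiv1\ (\mathrm{mod}\ 8),\qquad u=3bw^2+cfj\ \text{ with }\ j\equiv j_0\ (\mathrm{mod}\ 24).$$
Here $j_0$ depends on $c$ and $\ff$ but not on $w$. By Poisson summation in $j$,
\begin{equation}\label{eq:pois}
A_\fd=\sum_w\phi\Big(\frac{3w^2}y\Big)\sum_{k\in R}\e\Big(\frac{kj_0}{24}+\frac{kw^2b}{8cf}\Big)\int_\C\phi\Big(\frac{24cft}y\Big)\e(-kt)\,dt.
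\end{equation}
By Poisson summation in $w$, the term $k=0$ is $X/\N\fd+O(y^2|cf|^{-2})$. These errors sum to $O(y^2\ell^2)$.

For the terms $k\ne0$, restrict to $\N\ff\asymp E$ and to one class $j_0$. We may assume $|k|^2\le |c|^2Ex^\varepsilon/y^2$, since the integral is negligible for larger $k$. The variable $t$ lies in a disc of area $O(y^2/(|c|^2E))$. Collecting terms according to $n=kw^2$, we bound the sum over $\ff$ by
$$\frac{y^2}{|c|^2E}\sup_t\sum_\ff\Big|\sum_n\gamma_n(t)\,\e\Big(\frac{nb}{8cf}\Big)\Big|.$$
Here $\gamma_n(t)$ is independent of $\ff$ and supported on $|n|^2\ll|c|^2Ex^\varepsilon$. The divisor bound gives $\sum|\gamma_n(t)|^2\ll|c|^2Ex^{2\varepsilon}/y$. By Lemma \ref{lem:space}, a disc of radius $|c|^{-1}E^{-1/2}$ contains $O(1)$ of the points $b/(8cf)$. Cauchy's inequality and \eqref{eq:LS} therefore give the bound
$$\frac{y^2}{|c|^2E}\,E^{1/2}\big(|c|^4E^2x^{3\varepsilon}/y\big)^{1/2}\ll x^{2\varepsilon}y^{3/2}E^{1/2}\ll Xx^{2\varepsilon-\delta/2}.$$
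It remains to sum over $O(x^{2\eta})$ values of $c$ and $O(\ell)$ dyadic ranges.
\end{proof}

\section{The symbol $[n]$.}

For $0\ne d\in R$, let $\chi_d$ be the quadratic Jacobi symbol of $R$ whose denominator is the odd part of $d$. For odd $n=r+s\omega\in\OO$ put
$$[n]=\leg rs\ \text{ if $s$ is odd},\qquad [n]=\leg sr\ \text{ otherwise}.$$
This is nonzero exactly when $n$ is primitive. \medskip

Let $n_j=r_j+s_j\omega$ $(j=1,2)$ be primitive, with $n_1\equiv n_2$ (mod $8$), and put $\Delta=r_1s_2-r_2s_1$. Choose $t\in\OO$ with $\det(t,n_2)=1$. Then
\begin{equation}\label{eq:a}
n_1=an_2+\Delta t
\end{equation}
for some $a\in R$. The {\it multiplier} $a$ is well defined and invertible modulo $\Delta$, and $a\equiv1$ (mod $8$). If $\Delta=0$, then $a=1$ and $n_1=n_2$.

\begin{lem}\label{lem:recip}
If $\Delta\neq0$, then $\chi_\Delta(a)=[n_1][n_2]$.
\end{lem}

\begin{proof}
Interchanging the coordinates if necessary, assume that $s_1,s_2$ are odd. For each prime $\fq$ of $R$ consider the product of Hilbert symbols
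$$h_\fq=(s_1s_2,\Delta)_\fq\,(s_1,s_2)_\fq.$$
Since $-1$ is a square, $(c,c)_\fq=1$ for all $c$. Since $s_1/s_2\equiv1$ (mod $8$) is a $\lambda$-adic square, $h_\lambda=1$. By Hilbert reciprocity it suffices to prove, for odd $\fq$ with valuation $v$, that
$$h_\fq=\leg a\fq^{v(\Delta)}\leg{r_1}\fq^{v(s_1)}\leg{r_2}\fq^{v(s_2)},$$
where a factor with exponent $0$ is read as $1$.

If $\fq\nmid s_1s_2$, this holds because $s_1\equiv as_2$ (mod $\Delta$). If $\fq\mid s_1$ and $\fq\nmid s_2$, it holds because $\Delta\equiv r_1s_2$ is a unit modulo $\fq$, and the opposite case is the same. Finally, let $\fq$ divide both $s_1$ and $s_2$. Then $r_1,r_2$ are units at $\fq$ and $r_1\equiv ar_2$ (mod $\fq$). The numbers $r_1s_2/\Delta$ and $-r_2s_1/\Delta$ have sum $1$, so their Hilbert symbol is $1$. Expanding this relation gives $h_\fq=(r_1r_2,\Delta)_\fq(r_1,s_1)_\fq(r_2,s_2)_\fq$, as required.
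\end{proof}

\begin{lem}\label{lem:mult}
For $m,n\in\OO$ prime to $6$ we have $[mn]=c\,[n]\leg n{m'}_L$, where $|c|\le1$ and $c$ depends only on $m$ and on $n$ modulo $8$. The last factor is the quadratic Jacobi symbol of $L$.
\end{lem}

\begin{proof}
If $m$ is not primitive, take $c=0$. Otherwise both sides vanish unless $n$ is primitive and prime to $m'$, and in that case $mn$ is primitive. Let $n_1\ne n_2$ be two such elements, congruent modulo $8$. The pair $mn_1,mn_2$ has determinant $mm'\Delta$, and its multiplier $a_1$ satisfies $n_1\equiv a_1n_2$ (mod $m'\Delta$). Hence $a_1\equiv a$ (mod $\Delta$). Since $\OO/m'\cong R/mm'$, we also have $\chi_{mm'}(a_1)=\leg{n_1n_2}{m'}_L$. Lemma \ref{lem:recip} now gives
$$[mn_1][mn_2]=[n_1][n_2]\leg{n_1n_2}{m'}_L,$$
which is the assertion.
\end{proof}

\begin{lem}\label{lem:osc}
For every $\eta>0$ there is $\eta'>0$ with the following property. Let $k$ be $K$ or $L$, of degree $g$, and let $Z^\eta\ll M_1,M_2\ll Z$. Let $m$ and $n$ run over the nonzero integers of $k$ all of whose conjugates are $O(M_1^{1/g})$ and $O(M_2^{1/g})$ respectively, with $m$ odd. If $|\alpha_m|,|\gamma_n|\le1$, then
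$$S=\sum_{m,n}\alpha_m\gamma_n\leg nm_k\ll M_1M_2Z^{-\eta'}.$$
\end{lem}

\begin{proof}
Put $j=\lceil3/\eta\rceil$, so that $M_2^j\gg M_1^3$. H\"older's inequality gives
$$|S|^j\ll M_1^{j-1}\Big|\sum_t\gamma'_t\sum_m\alpha'_m\leg tm_k\Big|,$$
where $t=n_1\cdots n_j$, $\gamma'_t\ll Z^\varepsilon$ and $|\alpha'_m|\le1$. Apply Cauchy's inequality in $t$, with a smooth majorant for its range. If the ideal $(m_1m_2)$ is not a square, then $\leg t{m_1m_2}_k$ is a nontrivial character to a modulus of norm $O(M_1^2)$, and its smoothed sum is $O(1)$ by Poisson summation. There are $O(M_1Z^\varepsilon)$ other pairs $m_1,m_2$. Hence $|S|^j\ll Z^{2\varepsilon}M_1^{j-1/2}M_2^j$.
\end{proof}

We compare the primes with the integers free of small prime factors. Put $P_0=\exp(\sqrt\ell)$. Let $\Lambda^\sharp(n)=C/V(P_0)$ if $n$ has no prime factor of norm less than $P_0$, and $\Lambda^\sharp(n)=0$ otherwise. Define
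$$\beta(n)=\Lambda_0(n)-\Lambda^\sharp(n)\ \text{ for primitive } n,\qquad \beta(n)=0\ \text{ otherwise}.$$

\begin{prop}\label{prop:SW}
Let $F,Z,q,\xi$ be as in \eqref{eq:mitsui}, with $24\mid q$, and let $\psi(n)=1$ or $\psi(n)=[n]$. Then for every $\nu\in\OO$,
$$\sum_{n\equiv\nu\ (q)}\beta(n)\psi(n)F_\xi(n/T)\ll Z\ell^{-B}.$$
\end{prop}

\begin{proof}
We may assume that $\nu$ is prime to $q$, since otherwise every term vanishes. An imprimitive $n$ on which $\Lambda_0$ or $\Lambda^\sharp$ is nonzero is divisible by some $c\in R$ with $|c|^4\ge P_0$. So we may drop the condition of primitivity at a cost of $O(Z\ell P_0^{-1/2})$.

There is an absolute constant $0<\eta_0<1/2$ such that the sum of $[n]F_\xi(n/T)$ over any odd residue class, to any modulus in $R$ divisible by $\lambda$, is $O(Z^{1-\eta_0})$. Indeed, the congruence restricts $r$ and $s$ separately, and Fourier inversion separates them in $F$. Thus Lemma \ref{lem:osc} applies with $k=K$ and $M_1=M_2=Z^{1/2}$. Put $U=Z^{\eta_0/20}$. Splitting into classes modulo $q\N\fd$, we obtain
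\begin{equation}\label{eq:spinI}
\sum_{\N\fd\le U^2}\Big|\sum_{n\in\fd,\ n\equiv\nu\ (q)}[n]F_\xi(n/T)\Big|\ll|q|^4Z^{1-\eta_0/2}.
\end{equation}

Take the weights \eqref{eq:FL} of level $U^2$ for the primes $\fP\nmid q$ of norm less than $P_0$. Here $s\gg\sqrt\ell$. We may replace $\Lambda^\sharp(n)$ by $CV(P_0)^{-1}\sum_{\fd\mid n}\theta^+(\fd)$. For the difference is majorized by the same expression with $\theta^+-\theta^-$, whose smoothed sum saves any power of $\ell$, by \eqref{eq:FL} and Poisson summation. When $\psi=1$, Poisson summation and \eqref{eq:FL} then give for $\Lambda^\sharp$ the main term of \eqref{eq:mitsui}. This settles that case. When $\psi=[\,\cdot\,]$, the contribution of $\Lambda^\sharp$ is covered by \eqref{eq:spinI}.

It remains to treat $\Lambda_0(n)[n]$. Prime powers are negligible, so we may use the von Mangoldt function $\Lambda$ of $L$ and Vaughan's identity
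$$\Lambda(n)=\sum_{\substack{\fm\mid n\\ \N\fm\le U}}\mu(\fm)\log\frac{\N n}{\N\fm}-\sum_{\substack{\fm\fd\mid n\\ \N\fm,\N\fd\le U}}\mu(\fm)\Lambda(\fd)+\sum_{\substack{\fm\fd\mid n\\ \N\fm,\N\fd>U}}\mu(\fm)\Lambda(\fd).$$
The first two terms are covered by \eqref{eq:spinI}, applied to $F$ and to $F\log\N$. In the third, write $n=mk$ with $m$ a balanced generator of $\fm$. Split $\N m$ dyadically, and split $m$ and $k$ into classes modulo $q$. Separate the variables in $F_\xi(mk/T)$ by Fourier inversion on the group $\mathcal U\cong(\C^\times)^2$. These steps cost a power of $\ell$. Both $m$ and $k$ are balanced and have norm greater than $U$, so Lemmas \ref{lem:mult} and \ref{lem:osc} save a power of $Z$.
\end{proof}

\section{The forms $Q_d$.}

Keep the notation \eqref{eq:Z}. Fix a compact set $\mathcal C\subset\mathcal U$ and a class $\nu$ modulo $24$. Let $\mathcal N$ be the set of primitive $n\equiv\nu$ (mod $24$) with $n/T\in\mathcal C$. It has $O(Z)$ elements. A pair $n_1,n_2\in\mathcal N$ has a determinant $\Delta\ll T^2$, divisible by $24$, and a multiplier $a\equiv1$ (mod $24$). Given $n_1$ and $\Delta$, the element $n_2$ is determined modulo $Rn_1$. Hence
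\begin{equation}\label{eq:pairs}
\text{each value of $\Delta$ arises from $O(Z)$ pairs.}
\end{equation}

For $d\mid q$ in $R$, and functions $\gamma_1,\gamma_2$ on $\mathcal N$, define the Hermitian form
$$Q_{q,d}(\gamma_1,\gamma_2)=\sum_{n_1,n_2\in\mathcal N,\ q\mid\Delta}\gamma_1(n_1)\overline{\gamma_2(n_2)}\,\chi_d(a).$$
Write $Q_{q,d}(\gamma)=Q_{q,d}(\gamma,\gamma)$ and $Q_d=Q_{d,d}$. If $h$ runs over representatives of $\mathbb{P}^1(R/q)$, then
$$Q_{q,d}(\gamma)=\sum_h\Big|\sum_{t\in(R/q)^\times}\chi_d(t)\sum_{n\equiv th\ (q)}\gamma(n)\Big|^2.$$
So the form is positive semidefinite, and
\begin{equation}\label{eq:polar}
|Q_{q,d}(\gamma_1,\gamma_2)|\le Q_{q,d}(\gamma_1)+Q_{q,d}(\gamma_2).
\end{equation}
The fibres of $\mathbb{P}^1(R/qc)\to\mathbb{P}^1(R/q)$ have at most $|c|^2\tau(c)$ elements. Using Cauchy's inequality, we get
\begin{equation}\label{eq:mono}
Q_{q,d}(\gamma)\le|c|^2\tau(c)\,Q_{qc,d}(\gamma),\qquad\text{while}\qquad Q_{dc^2,d}=Q_{dc^2}.
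\end{equation}
Put
$$\mathcal V(D)=\sup_{|\gamma|\le1}\ \sum_{D\le|d|^2<2D}Q_d(\gamma).$$

\begin{lem}\label{lem:V1}
For $1\le D\le Z^{1/2}$ we have $\mathcal V(D)\ll D^\varepsilon\big(Z^2D^{-1/2}+Z^{3/2}D\big)$.
\end{lem}

\begin{proof}
Put $S(\xi)=\sum_n\gamma(n)\e(\xi\cdot n)$. Let $S^*(q)$ be the sum of $|S(\xi)|^2$ over the points $\xi\in(K/R)^2$ with exact denominator $q$. By Parseval's identity,
$$Q_d(\gamma)=|d|^{-4}\sum_{h\in(R/d)^2}\overline{S(h/d)}\sum_{t\in(R/d)^\times}\chi_d(t)S(th/d).$$
Let $d^*$ be the conductor of $\chi_d$, that is, the product of the odd primes dividing $d$ to an odd power. The inner sum vanishes unless $d^*$ divides the exact denominator of $h/d$. Hence
$$Q_d(\gamma)\le|d|^{-2}\sum_{d^*\mid q\mid d}S^*(q).$$
In this sum $d/q$ is a square times a divisor of $\lambda q$. So a given $q$ occurs for $O(\tau(q)D^{1/2}/|q|)$ values of $d$.

Next we count the points $(h_1/q,h_2/q)$ with exact denominator $q$ and $|q|^2\asymp E\ll T^2$ in a ball of radius $1/T$. The divisors $g_j=\gcd(h_j,q)$ are coprime, so one of them, say $g_1$, satisfies $|g_1|^2\ll E^{1/2}$. For fixed $g_1$, distinct fractions $h_1/q$ are $\gg|g_1|^2/E$ apart. Each of them determines $q$ and leaves $O(1)$ choices for $h_2$. The number of points is therefore
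$$\ll\sum_{|g_1|^2\ll E^{1/2}}\Big(1+\frac{E^2}{|g_1|^4T^2}\Big)\ll E^{1/2}+E^2Z^{-1/2}.$$
By \eqref{eq:LS}, the moduli with $|q|^2\asymp E$ contribute
$$\ll D^{\varepsilon-1}(D/E)^{1/2}\big(E^{1/2}+E^2Z^{-1/2}\big)Z^2$$
to $\mathcal V(D)$. Now sum over dyadic $E\ll D$.
\end{proof}

This bound gives no saving near $D=Z^{1/2}$. There we enlarge the modulus and then pass to the complementary divisor.

\begin{lem}\label{lem:V2}
For $Z^{9/20}\le D\le Z^{11/20}$ we have $\mathcal V(D)\ll Z^{2-1/40+\varepsilon}$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{eq:D1}
\mathcal V(D_1)\ll Z^{19/10+\varepsilon}\qquad\text{for } D_1\asymp Z^{3/5}.
\end{equation}
Splitting $\gamma$ in two, we may assume that $|s|\gg T$ on its support, the case $|r|\gg T$ being symmetrical. Let $\sigma\ge0$ be a smooth radial function with compact support in $\C^\times$, equal to $1$ for $1\le|c|\le2$. We bound $\sum_d\sigma(d/\sqrt{D_1})Q_d(\gamma)$. The terms $n_1=n_2$ give $O(D_1Z)$. In the others put $\Delta=df$ and $\gamma^*(n)=\gamma(n)[n]$. By Lemma \ref{lem:recip} their sum is
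$$\sum_{|f|^2\ll Z^{2/5}}\ \sum_{n_1,n_2:\ f\mid\Delta}\gamma^*(n_1)\overline{\gamma^*(n_2)}\,\chi_f(a)\,\sigma\Big(\frac\Delta{f\sqrt{D_1}}\Big).$$
If $|f|^2\le Z^{1/4}$, then $|\Delta|^2\ll Z^{17/20}$. By \eqref{eq:pairs} these terms give $O(Z^{37/20+\varepsilon})$.

Now let $|f|^2\asymp E\ge Z^{1/4}$, and put
$$t_1=\frac{s_1}T,\qquad t_2=\frac{s_2}T,\qquad t_3=\frac{T^2}{\sqrt{ED_1}}\Big(\frac{r_1}{s_1}-\frac{r_2}{s_2}\Big).$$
The weight is $\sigma(t_1t_2t_3\sqrt E/f)$. After inserting fixed cutoffs for $|t_1|\asymp|t_2|\asymp1$, this is a smooth function on $\C^3$ whose support and derivatives are bounded uniformly in $f$. So its Fourier transform has an integrable majorant independent of $f$. Each character of $(t_1,t_2,t_3)$ is the product of a function of $n_1$ and a function of $n_2$, both of modulus $1$ and independent of $f$. By \eqref{eq:polar} and Lemma \ref{lem:V1}, this range contributes
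$$\ll\mathcal V(E)\ll Z^\varepsilon(Z^{15/8}+Z^{19/10}).$$
This proves \eqref{eq:D1}.

Finally put $Y=Z^{3/5}/D\le Z^{3/20}$. There are $\asymp Y^{1/2}$ elements $c$ with $|c|^4\asymp Y$, and for each of them \eqref{eq:mono} gives $Q_d(\gamma)\ll Y^{1+\varepsilon}Q_{dc^2}(\gamma)$. Average over $c$, noting that each modulus is of the form $dc^2$ in $O(Z^\varepsilon)$ ways. By \eqref{eq:D1} we obtain $\mathcal V(D)\ll Y^{1/2}Z^{19/10+3\varepsilon}$, which suffices.
\end{proof}

\begin{prop}\label{prop:Q}
Put $\mathcal Q(\gamma)=\sum_{|d|^2\le Z^{11/20}}Q_d(\gamma)$. Let $\gamma(n)=\beta(n)\psi(n)F_\xi(n/T)$, where $F$ is supported in $\mathcal C$ and $\psi$ is as in Proposition \ref{prop:SW}. Then $\mathcal Q(\gamma)\ll Z^2\ell^2$ for all $\xi$. Moreover, for every $B$ we have $\mathcal Q(\gamma)\ll Z^2\ell^{-B}$ when $|\xi|\le\ell^B$.
\end{prop}

\begin{proof}
We have $\gamma\ll\ell$. By Lemmas \ref{lem:V1} and \ref{lem:V2}, the moduli with $|d|^2\ge D_0$ contribute $O(Z^2\ell^2(D_0^{-1/3}+Z^{-1/50}))$. Taking $D_0=1$ gives the first assertion. For the second take $D_0=\ell^{3B+6}$. For each smaller modulus apply Proposition \ref{prop:SW}, with $q=24d$ and a sufficiently large exponent.
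\end{proof}

\section{The bilinear sum.}

\begin{prop}\label{prop:II}
Let $0<\delta<1/10$, and let $m$ denote a generator of the ideal $\fm$. For every $B$,
$$\sum_{x^{1/2+\delta}<\N\fm\le2x^{3/4-\delta}}\Big|\sum_{n\in\OO}\beta(n)A(mn)\Big|\ll X\ell^{-B}.$$
\end{prop}

The inner sum does not depend on the generator, so we take $m$ balanced. Restrict to $\N m\asymp x/Z$, where $x^{1/4+\delta}\ll Z\ll x^{1/2-\delta}$, and to one class of $m$ modulo $24$, necessarily prime to $6$. Then $mn\equiv z_0$ confines $n$ to one class $\nu$ modulo $24$. If $A(mn)\ne0$, then $n/T$ lies in a fixed compact subset of $\mathcal U$. Choose $F$ equal to $1$ on this set, let $\mathcal C$ be its support, and put $\gamma(n)=\beta(n)F(n/T)$ on $\mathcal N$. By Cauchy's inequality in $m$, it is enough to prove for every $B$ that
\begin{equation}\label{eq:goal}
\sum_{n_1,n_2\in\mathcal N}\gamma(n_1)\overline{\gamma(n_2)}\,I(n_1,n_2)\ll Zy^2\ell^{-B},
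\end{equation}
where
$$I(n_1,n_2)=\sum_{m\in\OO}A^*(mn_1)A^*(mn_2).$$
By the divisor bound, the terms $n_1=n_2$ contribute $O(x^{3/4+\varepsilon})$. This is acceptable because $Z\gg x^{1/4+\delta}$. \medskip

Assume from now on that $\Delta\ne0$, and put $q=\Delta/3$. Let $v(z)$ be the coefficient of $\omega$ in $z$. The pairing $v(mn)$ is unimodular, so $m\mapsto v(m\,\cdot\,)$ identifies $\OO$ with its $R$-dual. By \eqref{eq:a}, the equations $v(mn_j)=3w_j^2$ $(j=1,2)$, for given $w_j\in R$, have a solution $m\in\OO$ if and only if
\begin{equation}\label{eq:cong}
w_1^2\equiv aw_2^2\pmod q,
\end{equation}
and the solution is then unique. Put $\Theta=\ell^{B+3}$.

\subsection{Small determinants.}

\begin{lem}\label{lem:fixed}
For fixed $\Delta\neq0$, the sum of $I(n_1,n_2)$ over the pairs of determinant $\Delta$ is $O(\tau(\Delta)y^2)$. If $|\Delta|\ge T^2/\Theta$, then $O(\Theta^8)$ of these pairs have any given multiplier.
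\end{lem}

\begin{proof}
By \eqref{eq:a}, two pairs with the same $\Delta$ and $a$ differ by an element $g\in\mathrm{SL}_2(R)$. The entries of $g$ are $O(T^2/|\Delta|)$, which gives the second assertion.

For the first, fix $a,w_1,w_2$, and consider the triples $(m,n_1,n_2)$ which contribute with these data. Define $k\in R^2$ by $v(m\,\cdot\,)=\det(k,\cdot\,)$, so that $|k|\ll y/T$. The matrix with columns $kT/y$ and $n_1/T$ has bounded entries, and its determinant $3w_1^2/y$ has absolute value $\asymp1$. The element $g$ relating two triples carries one such matrix to the other, so its entries are bounded. Hence there are $O(1)$ triples.

It remains to count the solutions $(a,w_1,w_2)$ of \eqref{eq:cong} with $|w_j|^2\asymp y$. Put $f=\gcd(w_2^2,q)$. Then $f$ divides $w_1^2$ and $w_2^2$, which leaves $O(y/|f|)$ choices for each $w_j$. After that there are $O(|f|^2)$ choices for $a$. Summing over $f\mid q$ proves the lemma.
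\end{proof}

Fix a smooth radial function $\kappa:\C\to[0,1]$ which is $0$ for $|c|\le1$ and $1$ for $|c|\ge2$. By Lemma \ref{lem:fixed}, inserting the factor $\kappa(\Theta\Delta/T^2)$ changes the off-diagonal part of \eqref{eq:goal} by $O(Zy^2\ell^3\Theta^{-2})$, which is acceptable. \medskip

For $w,t_1,t_2\in\C^2$ put
$$G(w;t_1,t_2)=\kappa\big(\Theta\det(t_1,t_2)\big)\,F_1(t_1)F_1(t_2)\,\Psi(mt_1)\Psi(mt_2).$$
Here $m\in L\otimes\mathbb{R}$ is determined by $v(mt_j)=3w_j^2$, and $F_1$ is a fixed cutoff equal to $1$ on $\mathcal C$. The function $G$ is smooth, its support is bounded, and its derivatives of order $j$ are $O(\Theta^{2j})$. Let $\hat G$ be its Fourier transform in $w$. By \eqref{eq:cong} and Poisson summation,
\begin{equation}\label{eq:P2}
\kappa\Big(\frac{\Theta\Delta}{T^2}\Big)I(n_1,n_2)=\frac{y^2}{|q|^4}\sum_{h\in R^2}\hat G\Big(\frac{h\sqrt y}q;\frac{n_1}T,\frac{n_2}T\Big)J(h;a,q),
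\end{equation}
where $J(h;a,q)$ is the sum of $\e(h\cdot w/q)$ over the solutions $w$ of \eqref{eq:cong} modulo $q$. \medskip

To evaluate $J(0;a,q)$, put $\Gamma(t,d)=\sum_{w\bmod d}\e(tw^2/d)$ for $t$ prime to $d$. Since $a$ is a $\lambda$-adic square, $\Gamma(at,d)=\chi_d(a)\Gamma(t,d)$. Detecting \eqref{eq:cong} by additive characters gives
\begin{equation}\label{eq:J0}
J(0;a,q)=|q|^2\sum_{d\mid q}g(d)\chi_d(a),\qquad g(d)=|d|^{-4}\sum_{t\in(R/d)^\times}|\Gamma(t,d)|^2.
\end{equation}
The function $g$ is multiplicative. We have $|\Gamma(t,d)|^2=|d|^2$ for odd $d$, and $|\Gamma(t,d)|^2=4|d|^2$ for $d=\lambda^j$ with $j\ge4$. Thus $g(c^j)=1-|c|^{-2}$ for odd primes $c$ and $j\ge1$, and $g(\lambda^j)=2$ for $j\ge4$. Consequently
\begin{equation}\label{eq:g1}
g(d)\ll1,\qquad g(d)=\sum_{k\mid d}g_1(k)\quad\text{with}\quad g_1(k)\ll|k|^{-2}.
\end{equation}

\subsection{The terms $h\neq0$.}

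Write $q=q_1q_2$ with $q_1$ squarefull, $q_2$ squarefree and $(q_1,q_2)=1$. As $8\mid q$, the factor $q_2$ is odd.

There are $O(Zx^{-\delta/8})$ determinants with $|q_1|^2>x^{\delta/4}$. For each of them, both the left side of \eqref{eq:P2} and the term $h=0$ have sum $O(x^\varepsilon y^2)$ over the pairs $n_1,n_2$. This follows from Lemma \ref{lem:fixed}, and from \eqref{eq:pairs} and \eqref{eq:J0}, respectively. Both are nonnegative, so the terms $h\ne0$ for these determinants contribute $O(Zy^2x^{2\varepsilon-\delta/8})$ to \eqref{eq:goal}. \medskip

For the other determinants we sum over all multipliers. Let $c$ be an odd prime of $R$. If $a$ is not a square modulo $c$, then $J(h;a,c)=1$. If $a\equiv b^2$, then $J(h;a,c)+1$ is $|c|^2$ times the number of signs for which $\pm bh_1+h_2\equiv0$. So the sum of $|J(h;a,c)|$ over the units $a$ is at most $2|c|^2$ if $c\nmid h$, and at most $2|c|^4$ in any case. The Chinese remainder theorem, with the trivial bound modulo $q_1$, gives
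$$\sum_{a\in(R/\Delta)^\times}|J(h;a,q)|\ll x^{3\delta/4+\varepsilon}|q|^2\,|\gcd(h_1,h_2,q)|^2.$$
With $H=T^2/\sqrt y$, the factor $\hat G$ in \eqref{eq:P2} is $O(\Theta^{10}(1+|h|/H)^{-5})$, and
$$\sum_{h\ne0}|\gcd(h_1,h_2,q)|^2\Big(1+\frac{|h|}H\Big)^{-5}\ll\sum_{f\mid q}|f|^2\frac{H^4}{|f|^4}\ll\tau(q)\frac{Z^2}{y^2}.$$
By the second part of Lemma \ref{lem:fixed}, the total contribution to \eqref{eq:goal} is
$$\ll x^{3\delta/4+2\varepsilon}Z^2\sum_{0<|\Delta|\ll T^2}|\Delta|^{-2}\ll Zy^2x^{3\varepsilon-\delta/4},$$
since $Z\ll y^2x^{-\delta}$. This is acceptable.

\subsection{The term $h=0$.}

By \eqref{eq:J0}, this term contributes $y^2Z^{-1}\mathcal M$, where
$$\mathcal M=\sum_{n_1,n_2}\gamma(n_1)\overline{\gamma(n_2)}\,W\Big(\frac{n_1}T,\frac{n_2}T\Big)\sum_{3d\mid\Delta}g(d)\chi_d(a)$$
and $W(t_1,t_2)=9|\det(t_1,t_2)|^{-2}\hat G(0;t_1,t_2)$. The function $W$ is smooth with bounded support. It vanishes for $|\det(t_1,t_2)|\le1/\Theta$, and its derivatives of order $j$ are $O(\Theta^{2j+2})$. We must show that $\mathcal M\ll Z^2\ell^{-B}$. \medskip

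Split $\mathcal M=\mathcal M_1+\mathcal M_2$ by means of the weights $1-\kappa(d/T)$ and $\kappa(d/T)$. Put $\gamma_\xi(n)=\gamma(n)\e(\xi\cdot n/T)$. For $\xi=(\xi_1,\xi_2)\in\C^4$ and every $j$ we have
$$\hat W(\xi)\ll_j W^*(\xi):=\Theta^2(1+|\xi|/\Theta^2)^{-j}.$$
In $\mathcal M_1$ we have $|d|\le2T$, and \eqref{eq:mono} gives $Q_{3d,d}\ll Q_{9d}$. Fourier inversion and \eqref{eq:polar} therefore give
\begin{equation}\label{eq:M1}
\mathcal M_1\ll\int W^*(\xi)\big(\mathcal Q(\gamma_{\xi_1})+\mathcal Q(\gamma_{-\xi_2})\big)\,d\xi.
\end{equation}

In $\mathcal M_2$ write $\Delta=3df$, so that $|f|\ll T$. Since $a\equiv1$ (mod $3$), Lemma \ref{lem:recip} gives $\chi_d(a)=[n_1][n_2]\chi_f(a)$. With $\gamma^*(n)=\gamma(n)[n]$, we find from \eqref{eq:g1} that
$$\mathcal M_2=\sum_kg_1(k)\sum_{|f|\ll T}\ \sum_{n_1,n_2:\ 3kf\mid\Delta}\gamma^*(n_1)\overline{\gamma^*(n_2)}\,\chi_f(a)\,W_f\Big(\frac{n_1}T,\frac{n_2}T\Big),$$
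where $W_f(t_1,t_2)=W(t_1,t_2)\,\kappa(T\det(t_1,t_2)/(3f))$. By \eqref{eq:pairs}, the terms with $|k|>\Theta^2$ contribute
$$\ll Z^2\ell^3\Theta^2\sum_{|k|>\Theta^2}|k|^{-4}\ll Z^2\ell^3\Theta^{-2}.$$
On the support of $W$, the second factor of $W_f$ equals $1$ unless $T/|f|\ll\Theta$. Hence $\hat W_f\ll_j W^*$, uniformly in $f$. For $|k|\le\Theta^2$ we have $|9k^2f|^2\le Z^{11/20}$, and \eqref{eq:mono} gives $Q_{3kf,f}\ll|k|^3Q_{9k^2f}$. So the remaining terms of $\mathcal M_2$ are
\begin{equation}\label{eq:M2}
\ll\Theta^6\int W^*(\xi)\big(\mathcal Q(\gamma^*_{\xi_1})+\mathcal Q(\gamma^*_{-\xi_2})\big)\,d\xi.
\end{equation}

In \eqref{eq:M1} and \eqref{eq:M2}, the range $|\xi|\le\Theta^3$ saves any power of $\ell$, by the second assertion of Proposition \ref{prop:Q}. The range $|\xi|>\Theta^3$ does so too, by the first assertion, once $j$ is large. This proves \eqref{eq:goal}, and with it Proposition \ref{prop:II}. $\square$

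\section{Primes of the form $u^2-3uw^2+9w^4$.}

Fix a small $\delta>0$ and put $P=x^{1/4+\delta}$. The constants in the terms $O(\delta)$ below are absolute, and $x$ is large in terms of $\delta$. Let $S$ be the sum of $A(z)$ over the primitive $z$ with no prime factor of norm less than $P$. By \eqref{eq:Ac}, the imprimitive $z$ with no such factor have total weight $O(XP^{-1/2})$. Apply \eqref{eq:linear} with level $x^{3/4-\delta}$, so that $s=3+O(\delta)$. Together with \eqref{eq:mertens} and Proposition \ref{prop:I}, this gives
\begin{equation}\label{eq:lower}
S\ge\Big(\frac83\log2-O(\delta)\Big)\frac{CX}\ell.
\end{equation}

A composite $z$ counted in $S$ can be written as $z=mn$, where $n$ is a prime factor of least norm. Both factors are primitive. The ideal $\fm=(m)$ has no prime factor of norm less than $P$, and
$$\sqrt{x/2}\le\N\fm\le2x^{3/4-\delta}.$$
In particular $\fm$ has at most two prime factors. In what follows $\fm$ runs over ideals with these properties. If $\fd$ is squarefree and prime to $6$, and all its prime factors have norm less than $x^{1/10}$, then $\fm\fd$ is admissible and determines both $\fm$ and $\fd$. \medskip

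\noindent {\it Case 1:} $\N\fm\le x^{1/2+\delta}$. Here $\fm$ is prime. Majorize the condition that $n$ is prime by the upper weights \eqref{eq:FL}, of level $x^{1/5}$, for the primes $\fP\nmid6$ of norm less than $x^{1/10}$. By Proposition \ref{prop:I}, the contribution to $S$ is
$$\ll\frac X\ell\sum_\fm\frac1{\N\fm}+o\Big(\frac X\ell\Big)=O(\delta)\frac X\ell.$$

\noindent {\it Case 2:} $\N\fm>x^{1/2+\delta}$. The contribution is at most
$$\sum_\fm\frac1{\log(x/(2\N\fm))}\sum_{n\ \mathrm{primitive}}\Lambda_0(n)A(mn).$$
By Proposition \ref{prop:II} we may replace $\Lambda_0$ by $\Lambda^\sharp$. Then drop the condition that $n$ is primitive. Majorize $\Lambda^\sharp$ by means of the weights \eqref{eq:FL}, of level $x^{\delta/4}$, for the primes $\fP\nmid6$ of norm less than $P_0$. Proposition \ref{prop:I}, with $\delta/2$ in place of $\delta$, gives the upper bound
$$(1+o(1))\,CX\sum_\fm\frac1{\N\fm\,\log(x/\N\fm)}+o\Big(\frac X\ell\Big).$$
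By the prime ideal theorem, $\ell$ times the last sum is at most
$$\int_{1/2}^{3/4}\frac{dt}{t(1-t)}+\iint_{\substack{1/4\le t_1\le t_2\\ t_1+t_2\le3/4}}\frac{dt_1\,dt_2}{t_1t_2(1-t_1-t_2)}+o(1).$$
The first integral is $\log3$. In the second, the region has area $1/64$ and the integrand is at most $32$, so the integral is at most $1/2$. \medskip

Now
$$\frac83\log2-\log3-\frac12>0.24.$$
Subtracting the two cases from \eqref{eq:lower} and fixing $\delta$ small enough, we obtain
$$\sum_{z\ \mathrm{prime}}A(z)\ge\frac{CX}{5\ell}$$
for all large $x$. \medskip

Let $z$ be a prime element with $A(z)\ne0$. Then $\pi=zz'$ satisfies \eqref{eq:pi}, so $\N z=|\pi|^2\equiv13$ (mod $16$). In particular $\N z$ is not a square. Every prime of $L$ has residue degree $1$ or $2$, so $p=\N z$ is a rational prime. It splits completely in $\Q(\zeta_{12})$, whence $p\equiv13$ (mod $48$). The weights $A(z)$ are bounded. Each $p$ lies under four prime ideals, and each of these has $O(1)$ generators with $|z^{(1)}|\asymp|z^{(2)}|\asymp y$. Since $p\le2x$, we have proved the following.

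\begin{thm}\label{thm:primes}
For large $x$, the number of primes $p\le x$ with $p\equiv13$ (mod $48$) which are norms of Gaussian integers of the form \eqref{eq:pi} is $\gg x^{3/4}/\log x$.
\end{thm}

By Theorem \ref{thm:irr}, all of these primes greater than $13$ are irregular for $\Q(i)$. The Main Theorem and its Corollary follow.

\end{document}
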